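\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathsf D}
\newcommand{\ee}{\mathbf e}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}

\title[Weighted Zero-sums and Diophantine Inequalities]
{On Weighted Zero-sums and Diophantine Inequalities of Odd Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_1,\ldots,F_R$ be real forms of odd degrees at most $d$ in $n$ variables. Schmidt proved that, if $n$ is large in terms of $d$, $R$ and $E$, then for every large $N$ there is a nonzero integer vector $x$ with $|x|\le N$ and $|F_j(x)|\le N^{-E}|F_j|$ for all $j$. We ask how large $n$ has to be.

For cubic forms we show that $n\ge C(RE)^{16}$ suffices. In particular, any $R$ real cubic forms in $CR^{16}$ variables take arbitrarily small values simultaneously. The previous bound, due to Freeman, was $(10R)^{(10R)^5}$.

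For every odd $d$ we show that $n\ge\exp((\log 3RE)^{C(d)})$ suffices. The proofs reduce the problem to weighted zero-sums in finite abelian groups, the weights being the odd powers $\pm1,\pm2^k,\ldots,\pm N^k$. The same reduction gives zeros of odd polynomials with all coordinates in $\{0,\pm1\}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite additive abelian group and let $A$ be a set of nonzero integers. The weighted Davenport constant $\D_A(G)$ is the least $n$ such that any $g_1,\ldots,g_n\in G$ satisfy a relation $a_1g_1+\cdots+a_ng_n=0$ in which the $a_i$ lie in $A\cup\{0\}$ and are not all zero. Adhikari, Grynkiewicz and Sun \cite[Theorems 1.3 and 4.1]{AGS} showed that
\begin{equation}\label{ags}
\D_{\{\pm1\}}(G)\le\lfloor\log_2|G|\rfloor+1;
\end{equation}
see \cite{ACFKP} for cyclic groups. Once there are more subsequences than elements of $G$, two subsequences share a sum, and their difference is a plus-minus zero-sum. In \cite{AGS}, bounds of this kind are also iterated: one extracts disjoint signed blocks and then treats each block as a single term. We shall apply these two operations to polynomials of odd degree.

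Write $|x|$ for the maximum norm of a vector and $|F|$ for the largest absolute value of a coefficient of a form $F$. For odd $k$ and $d$, positive integers $N$ and $R$, and real $E\ge1$, we consider two constants.

\begin{itemize}
\item $\D_{k,N}(G)$ is the least $n$ such that, for any $g_1,\ldots,g_n\in G$, the equation $x_1^kg_1+\cdots+x_n^kg_n=0$ has a solution $x\in\Z^n$ with $0<|x|\le N$. It is $\D_A(G)$ for $A=\{\pm1^k,\ldots,\pm N^k\}$.
\item $\Omega(d,R,E)$ is the least $n$ with the following property. If $N$ is large in terms of $d$, $R$ and $E$, then for any real forms $F_1,\ldots,F_R$ of odd degrees at most $d$ in $n$ variables there is an $x\in\Z^n$ with
$$0<|x|\le N\quad\mbox{and}\quad|F_j(x)|\le N^{-E}|F_j|\quad(1\le j\le R).$$
\end{itemize}

Birch \cite{Birch} proved that $R$ rational forms of odd degrees at most $d$ have a nontrivial common rational zero when the number of variables is large enough. Schmidt \cite{Sch82} showed that $(10R)^5$ variables suffice for cubic forms, and Wooley \cite{Wooley} gave bounds of recursive type for higher degrees. Recently Lampert, Snowden and Ziegler \cite{LSZ} obtained a bound polynomial in $R$ for each fixed $d$.

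Much less is known for real coefficients. Pitman \cite{Pitman} showed that a real cubic form in enough variables takes arbitrarily small values at nonzero integer points. Using his work on additive forms \cite{Sch79}, Schmidt \cite{Sch80} then proved that $\Omega(d,R,E)$ is always finite. For one cubic form to take arbitrarily small values, Freeman \cite{Fre00} showed that about $3.6\cdot10^8$ variables suffice, and Chow \cite{Chow} lowered this slightly. For $R$ cubic forms, Freeman \cite{Fre04} obtained the bound $(10R)^{(10R)^5}$. We know of no explicit bound for $d\ge5$. The natural question is whether inequalities, like equations, need only polynomially many variables. We answer it affirmatively for cubic forms, and obtain a quasi-polynomial bound in every odd degree.

We begin with an analogue of \eqref{ags} for power weights.

\begin{Theorem}\label{thm-dav}
Let $d$ be odd and $E\ge1$. There are constants $C=C(d)$ and $N_0=N_0(d,E)$ such that
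$$\D_{d,N}(G)\le CE^2$$
whenever $N\ge N_0$ and $G$ is an abelian group with $|G|\le N^E$.
\end{Theorem}

For cyclic $G$ this is a quantitative form of the odd degree case of \cite{Sch79}. Neither of our constants can grow more slowly than linearly, as the next example shows.

\medskip
\noindent{\it Example.} Let $N\ge2$, $a=N^d+1$ and $k=\lfloor E/(d+1)\rfloor$, so that $a^k<N^E$. If $0<|x|\le N$, then $\sum_{i=0}^ka^ix_i^d$ is a nonzero integer, because its last nonzero term outweighs all the earlier ones. Taking $R$ copies of this form in separate variables gives $\Omega(d,R,E)>RE/(d+1)$. Dropping the last term and reducing modulo $a^k$ gives $\D_{d,N}(\Z/a^k\Z)>k$.

\medskip

The main result of the paper is the following.

\begin{Theorem}\label{thm-ineq}
There is an absolute constant $C$ such that
$$\Omega(3,R,E)\le C(RE)^{16}.$$
For every odd $d$ there is a constant $C(d)$ such that
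$$\Omega(d,R,E)\le\exp\big((\log3RE)^{C(d)}\big).$$
\end{Theorem}

Take $E=1$ and let $N\to\infty$. We see that, for any $R$ real cubic forms in at least $CR^{16}$ variables and any $\varepsilon>0$, the inequalities $|F_j(x)|<\varepsilon$ have a nonzero integer solution. Theorem \ref{thm-ineq} also says something about equations. If the $F_j$ have integer coefficients of size at most $\Lambda$ and $n\ge\Omega(d,R,E)$, then taking $N>\Lambda^{1/E}$ gives a nonzero common zero with $|x|\ll_{d,R,E}\Lambda^{1/E}$.

We do not obtain a polynomial bound for $d\ge5$. We have not tried to optimize the exponent $16$, and we claim no improvement on \cite{Chow} for a single cubic form.

Theorem \ref{thm-ineq} is deduced from a statement about finite groups. Call a polynomial with coefficients in $G$ {\it odd} if all its monomials have odd total degree.

\begin{Theorem}\label{thm-poly}
For every odd $d$ there is a constant $C=C(d)$ with the following property. Let $E\ge1$, and let $F$ be an odd polynomial of degree at most $d$ with coefficients in $G$ in $n\ge\exp((\log3E)^C)$ variables.
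\begin{itemize}
\item[(i)] If $|G|\le2^E$, then $F(x)=0$ for some nonzero $x\in\{0,\pm1\}^n$.
\item[(ii)] If $|G|\le N^E$ and $N\ge N_0(d,E)$, then $F(x)=0$ for some $x\in\Z^n$ with $0<|x|\le N$.
\end{itemize}
When $d=3$, it is enough that $n\ge(E+1)^{10}$ in {\rm(i)} and that $n\ge CE^{16}$ in {\rm(ii)}.
\end{Theorem}

Part (i) is a nonlinear version of \eqref{ags}, and \eqref{ags} is the only arithmetic fact used in its proof.

Several ingredients come from earlier work. Removing mixed terms by choosing vectors one after another is the method of Brauer \cite{Brauer} and Birch \cite{Birch}, on which \cite{Pitman} and \cite{Sch80} also rest. For cubic forms, the device of choosing a vector inside a space prepared beforehand is used by Freeman \cite{Fre00}; see also \cite{LSP}. The families of linear orders in Section \ref{sec-asymp} are due to Hajnal and Spencer \cite{Spencer}. The weights of Lemma \ref{lem-weights} are in the spirit of Kamae and Mend\`es France \cite{KMF}, and the extremal choice in the proof of Theorem \ref{thm-dav} resembles the normalization of Davenport and Lewis \cite{DL}. To our knowledge, the new points are Theorem \ref{thm-dav} and the observation that $m$ variables can be separated in $O_d(\log\log m)$ rounds, each of which solves only weighted zero-sum problems.

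Theorem \ref{thm-dav} is proved in Section \ref{sec-dav}. Section \ref{sec-notation} sets up the language of block substitutions. Section \ref{sec-cubic} gives the basic reduction and the cubic case of Theorem \ref{thm-poly}. Section \ref{sec-asymp} treats all odd degrees and derives Theorem \ref{thm-ineq}.

\section{Proof of Theorem 1.1}\label{sec-dav}

The case $d=1$ is the argument behind \eqref{ags}.

\begin{Lemma}\label{lem-box}
If $(M+1)^n>|G|$, then $\D_{1,M}(G)\le n$. If $2^n>|G|$, then $\D_{k,1}(G)\le n$ for every odd $k$.
\end{Lemma}

\begin{proof}
Two vectors $u,u'\in\{0,\ldots,M\}^n$ satisfy $\sum u_ig_i=\sum u_i'g_i$, and we take $x=u-u'$. If $M=1$, then $x_i^k=x_i$ for odd $k$.
\end{proof}

For the rest of this section $d\ge3$ is odd. Write $\ee(t)=e^{2\pi it}$, let $\|t\|$ be the distance from $t$ to $\Z$, and put
$$S(b/q)=\frac1q\sum_{r=1}^q\ee(br^d/q).$$
This number depends only on the fraction $b/q$, and it is real because $d$ is odd. We quote two classical estimates.

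\begin{Lemma}\label{lem-weyl}
{\rm(a) (\cite[Theorem 4.2]{Vaughan})} If $\gcd(b,q)=1$, then $S(b/q)\ll_dq^{-1/d}$.

{\rm(b) (Weyl; see \cite[Proposition 4.3]{GT})} There is a constant $C_0=C_0(d)$ with the following property. If $0<\delta\le1/2$ and $|\sum_{y=1}^M\ee(\alpha y^d)|\ge\delta M$, then $\|q\alpha\|\le\delta^{-C_0}M^{-d}$ for some integer $q$ with $1\le q\le\delta^{-C_0}$.
\end{Lemma}

If $\gcd(b,q)=1$ and $q\ge2$, then $|S(b/q)|<1$, since the terms $r=1$ and $r=q$ differ. Together with (a), this gives a constant $\sigma=\sigma(d)>0$ such that
\begin{equation}\label{gauss}
|S(b/q)|\le q^{-2\sigma}\quad\mbox{whenever }\gcd(b,q)=1.
\end{equation}

Let $P\ge2$ and $X\ge P^5$. We call $\alpha\in\R/\Z$ {\it $X$-major} if
$$\alpha=b/q+\beta,\quad\gcd(b,q)=1,\quad1\le q\le P,\quad|\beta|\le PX^{-d}.$$
Here $q$ and $\beta$ are determined by $\alpha$. The next lemma gives an exponential sum over $d$-th powers that is essentially nonnegative near fractions with denominator at most $Y$. It is important that the constants in (i) do not depend on $Y$.

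\begin{Lemma}\label{lem-weights}
There are constants $c\in(0,1)$ and $C_1\ge1$, depending only on $d$, with the following property. Let $Y\ge1$, let $P$ be large in terms of $d$ and $Y$, and let $X\ge P^5$. Then there is a real-valued function
$$f(\alpha)=\sum_{0<|y|\le X}\mu(y)\,\ee(\alpha y^d)$$
such that:
\begin{itemize}
\item[(i)] $|f(\alpha)|\le C_1\big(q\max\{1,X^d|\beta|\}\big)^{-c}$ if $\alpha$ is $X$-major, and $|f(\alpha)|\le P^{-c}$ otherwise;
\item[(ii)] if $\alpha$ is $X$-major with $q\le Y$, then $f(\alpha)$ is within $P^{-2}$ of a number in $[0,1]$;
\item[(iii)] $f(\alpha)\ge1/2$ if $\|\alpha\|\le X^{-d}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\omega(t)=dt^{d-1}(1-|t|^d)$ for $|t|\le1$, and $\omega(t)=0$ otherwise. This function is even and Lipschitz, and $\omega(0)=0$. The substitution $u=t^d$ gives
$$\int\omega(t)\ee(st^d)\,dt=\int_{-1}^1(1-|u|)\ee(su)\,du=\Big(\frac{\sin\pi s}{\pi s}\Big)^2=:\mathcal K(s).$$
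For primes $p\le Y$, let $v_p$ be independent random integers in $[0,Y]$ with $\Pr(v_p\ge v)=p^{-\sigma v}$ for every integer $v\in[0,Y]$. For $p>Y$ put $v_p=0$. Then $W=\prod_pp^{v_p}$ is at most some $W_0=W_0(Y)$. Put $Z=X/2$ and
$$f(\alpha)=\mathbb E\ \frac WZ\sum_{y\in\Z}\omega\Big(\frac{Wy}Z\Big)\ee\big(\alpha(Wy)^d\big).$$
This function is real and has the required shape.

Let $\alpha$ be $X$-major. The function $\omega(t)\ee(Z^d\beta t^d)$ has Lipschitz constant $O_d(P)$. Split the sum over $y$ into classes modulo $q$ and compare each class with an integral. The total error is $O_d(W_0P^2/X)$, so for large $P$ we have
\begin{equation}\label{major}
\big|f(\alpha)-\mathfrak S\,\mathcal K(Z^d\beta)\big|\le P^{-2},\quad\mbox{where }\ \mathfrak S=\mathbb E\,S(W^db/q).
\end{equation}
If $\|\alpha\|\le X^{-d}$, then $\mathfrak S=1$ and $|Z^d\beta|\le1/8$, which gives (iii).

Write $b/q\equiv\sum_{p^a\|q}b_p/p^a\pmod1$ with $p\nmid b_p$. Replacing $r$ by a multiple coprime to $p$ does not change a complete sum modulo $p^a$. Hence, by the Chinese Remainder Theorem and independence,
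$$\mathfrak S=\prod_{p^a\|q}\mathfrak S_p,\qquad\mathfrak S_p=\mathbb E\,S(p^{dv_p}b_p/p^a).$$
Fix $p^a\|q$, and put $\rho=p^{-\sigma}$ and $u=\lceil a/d\rceil$. If $v_p\ge u$, the complete sum in $\mathfrak S_p$ equals $1$. If $v_p=u-j$ with $j\ge1$, then $a-dv_p\ge j$, and by \eqref{gauss} the sum has absolute value at most $\rho^{2j}$. Thus
\begin{equation}\label{local}
\big|\mathfrak S_p-\Pr(v_p\ge u)\big|\le\sum_{j=1}^u\Pr(v_p=u-j)\rho^{2j}.
\end{equation}
If $q\le Y$, then $\Pr(v_p\ge u)=\rho^u$, while the right side of \eqref{local} is at most $(1-\rho)\rho^u\sum_{j\ge1}\rho^j=\rho^{u+1}$. So $0<\mathfrak S\le1$, and (ii) follows from \eqref{major}.

For every $q$ we have $\Pr(v_p\ge v)\le\rho^v$, so \eqref{local} gives $|\mathfrak S_p|\le\rho^u/(1-\rho)$. Therefore
$$|\mathfrak S|\le q^{-\sigma/d}\prod_{p\mid q}(1-p^{-\sigma})^{-1}\ll_dq^{-\sigma/2d}.$$
Also $\mathcal K(Z^d\beta)\ll_d\max\{1,X^d|\beta|\}^{-2}$ and $q\max\{1,X^d|\beta|\}\le P^2$. The first bound in (i) now follows from \eqref{major}, with
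$$c=\min\Big\{\frac{\sigma}{2d},\ \frac1{4(C_0+d)}\Big\}.$$

Finally, suppose that $|f(\alpha)|>P^{-c}$, and put $\delta=P^{-2c}$. By partial summation, for large $P$ there are $W\le W_0$ and $M\le Z/W$ with $|\sum_{y=1}^M\ee(W^d\alpha y^d)|\ge\delta Z/W$. In particular $M\ge\delta Z/W$. Lemma \ref{lem-weyl}(b) gives $q'\le\delta^{-C_0}$ with $\|q'W^d\alpha\|\le\delta^{-C_0-d}(Z/W)^{-d}$. So $\alpha$ lies within $2^dP^{1/2}X^{-d}$ of a fraction with denominator $q'W^d\le W_0^dP^{1/2}$. For large $P$ this makes $\alpha$ $X$-major, which proves the second bound in (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dav}]
For $d=1$ use Lemma \ref{lem-box}. For $d\ge3$, let $c$ be as in Lemma \ref{lem-weights} and set
$$P=N^{1/10},\qquad\lambda=\frac c{200E},\qquad n=\lfloor4E/\lambda\rfloor+1.$$
Then $n\ll_dE^2$. Throughout the proof $N$ is large in terms of $d$ and $E$, and implied constants depend only on $d$ and $E$. Given $g_1,\ldots,g_n\in G$, let
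$$H=\{(\chi(g_1),\ldots,\chi(g_n)):\chi\in\mathrm{Hom}(G,\R/\Z)\}.$$
This is a subgroup of $(\R/\Z)^n$ with $|H|\le N^E$. We have $\sum x_i^dg_i=0$ if and only if $\sum x_i^d\theta_i=0$ for all $\theta\in H$.

\medskip
\textbf{Step 1:} Choosing the ranges of the variables.

A {\it frame} consists of a set $I\subseteq[1,n]$ and, for each $i\in I$, integers $Q_i$ and $L_i$ with $1\le Q_i\le L_i<P^5$. We put $X_i=N/L_i$, so that $X_i>P^5$. The variables outside $I$ will be zero, and the others will be $x_i=Q_iy_i$ with $|y_i|\le X_i$. For a frame, define
$$\kappa=P^{5(n-|I|)}\prod_{i\in I}L_i,\qquad
H_r=\{\theta\in H:\|Q_i^d\theta_i\|\le rX_i^{-d}\mbox{ for all }i\in I\}.$$
Fix a frame that maximizes $|H_1|\,|H_{P^2}|\,\kappa^{-\lambda}$. Comparison with the frame $I=[1,n]$, $Q_i=L_i=1$ shows that $\kappa^\lambda\le N^{2E}$. The empty frame has $\kappa^\lambda=N^{n\lambda/2}>N^{2E}$, so $I\ne\emptyset$.

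A {\it type} consists of a set $D\subseteq I$ and positive integers $q_i,B_i$ for $i\in I\setminus D$. Its {\it weight} is
$$T=P^{|D|}\prod_{i\in I\setminus D}q_iB_i.$$
A type determines a new frame, whose data we mark by primes:
$$Q_i'=q_iQ_i,\qquad L_i'=2q_iB_iL_i,\qquad I'=\{i\in I\setminus D:L_i'<P^5\}.$$
Then $\kappa'\le2^nT^5\kappa$. Moreover $H_r\subseteq H_r'$ for every $r$, because $X_i'\le X_i/q_i$. By maximality,
\begin{equation}\label{stable}
|H_r'|\le(2^nT^5)^\lambda|H_r|\quad\mbox{for }r=1\mbox{ and for }r=P^2.
\end{equation}

We assign a type to each $\theta\in H$. Let $D$ be the set of $i\in I$ for which $Q_i^d\theta_i$ is not $X_i$-major. For $i\in I\setminus D$ write $Q_i^d\theta_i=b_i/q_i+\beta_i$ as in the definition, and let $B_i$ be the least of $1,2,4,\ldots$ with $B_i\ge X_i^d|\beta_i|$. Let $T(\theta)$ be the weight of this type.

\medskip
\textbf{Step 2:} For $1\le U\le N^{2E/c}$ we have
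\begin{equation}\label{count}
|\{\theta\in H:T(\theta)\le U\}|\ll U^{c/2}|H_1|.
\end{equation}

Fix the type of some $\theta$ with $T(\theta)\le U$, and form the corresponding new frame. For $i\in I'$ we have
$$\|(Q_i')^d\theta_i\|\le q_i^dB_iX_i^{-d}\le(X_i')^{-d}.$$
Hence every element of this type lies in $H_1'$. By \eqref{stable}, there are $\ll U^{5\lambda}|H_1|$ such elements.

To count the types, we bound $m=\mathrm{lcm}\{q_i:i\in I\setminus D\}$. Consider the elements
$$\eta+j\theta,\qquad\eta\in H_{P^2},\quad j\in\Z,\quad0\le j<\min\{m,P\}.$$
For $i\in I\setminus D$, the number $Q_i^d(\eta_i+j\theta_i)$ lies within $2P^2X_i^{-d}$ of $jb_i/q_i$. Multiplying by $q_i^d$ shows that all these elements lie in $H'_{P^2}$. They are also distinct. Indeed, if $j\ne j'$, then some $q_i$ does not divide $j-j'$, and
$$\|(j-j')b_i/q_i\|\ge1/P>4P^2X_i^{-d}.$$
So \eqref{stable} gives $\min\{m,P\}\le2^nU^{5\lambda}$. As $2^nU^{5\lambda}\le2^nN^{1/20}<P$, we conclude that $m\le2^nU^{5\lambda}$.

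Each $q_i$ divides $m$, and by the divisor bound the $n$-th power of the number of divisors of $m$ is $\ll m$. Summing over $m$, we find $\ll U^{10\lambda}$ choices for the $q_i$. There are at most $2^n$ choices for $D$, and at most $(1+\log_2U)^n\ll U^\lambda$ choices for the $B_i$. Since $16\lambda\le c/2$, this proves \eqref{count}.

\medskip
\textbf{Step 3:} There is a solution $x$ with $0<|x|\le N$.

Let $Y=Y(d,E)\ge1$ be a constant to be chosen, and let $f_i$ be the function of Lemma \ref{lem-weights} for $X=X_i$. Put
$$\Pi(\theta)=\prod_{i\in I}f_i(Q_i^d\theta_i).$$
Lemma \ref{lem-weights}(i) gives $|\Pi(\theta)|\le(2C_1)^nT(\theta)^{-c}$. We estimate $\sum_{\theta\in H}\Pi(\theta)$ in three ranges.

The elements with $T(\theta)>N^{2E/c}$ contribute $O(|H|N^{-2E})=O(N^{-E})$.

By \eqref{count} and dyadic summation, the elements with $Y<T(\theta)\le N^{2E/c}$ contribute at most $KY^{-c/2}|H_1|$ in absolute value. Here $K=K(d,E)$ does not depend on $Y$. We choose $Y$ so that $KY^{-c/2}\le2^{-n-1}$.

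Now let $T(\theta)\le Y$. As $P>Y$, we have $D=\emptyset$ and $q_i\le Y$ for all $i\in I$. By Lemma \ref{lem-weights}(ii), $\Pi(\theta)\ge-O(P^{-2})$. By \eqref{count}, there are $O(|H_1|)$ such elements. They include all $\theta\in H_1$, for which $T(\theta)=1$ and, by Lemma \ref{lem-weights}(iii), $\Pi(\theta)\ge2^{-n}$.

Altogether, since $|H_1|\ge1$,
$$\sum_{\theta\in H}\Pi(\theta)\ge\big(2^{-n-1}-O(P^{-2})\big)|H_1|-O(N^{-E})>0.$$
Expanding the product, we find integers $y_i$ $(i\in I)$ with $0<|y_i|\le X_i$ such that
$$\sum_{\theta\in H}\ee\Big(\sum_{i\in I}(Q_iy_i)^d\theta_i\Big)\ne0.$$
The summand is a character of $H$, so it is trivial. Put $x_i=Q_iy_i$ for $i\in I$ and $x_i=0$ otherwise. Then $\sum x_i^dg_i=0$ and $0<|x|\le N$.
\end{proof}

\section{Terminology and Notation}\label{sec-notation}

A polynomial over $G$ is a finite formal sum of monomials in $x_1,\ldots,x_n$ with coefficients in $G$. A monomial {\it occurs} if its coefficient is nonzero. Such polynomials can be evaluated at integer points and composed with integer linear maps. Surplus variables can always be set equal to zero, and we do this without comment.

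A {\it block substitution of size $M$} is a substitution
$$x=y_1v_1+\cdots+y_mv_m,$$
where $v_1,\ldots,v_m\in\Z^n$ are nonzero vectors with pairwise disjoint supports and $|v_j|\le M$. It takes an odd polynomial of degree at most $d$ to another such polynomial. The composite of block substitutions of sizes $M$ and $M'$ is a block substitution of size $MM'$. If a block substitution of size $M$ turns $F$ into the zero polynomial, then $F(v_1)=0$ and $0<|v_1|\le M$.

Let $k$ be odd. We call $F$ {\it $k$-reduced} if no monomial occurring in $F$ has an exponent that is odd and less than $k$. Every polynomial is $1$-reduced. An odd polynomial of degree at most $d$ that is $(d+2)$-reduced is zero. Block substitutions preserve the property of being $k$-reduced. Indeed, the exponent of $y_j$ in the image of a monomial is a sum of exponents of that monomial, and if this sum is odd and less than $k$, then so is one of its terms.

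We shall colour the variables with the colours $1,\ldots,m$. A block substitution {\it respects the colours} if each $v_j$ is supported on a single colour, which is then given to $y_j$. Let $\pi$ be a linear order on the colours. The {\it last colour} of a monomial is the greatest, with respect to $\pi$, among the colours of its variables. We call $F$ {\it $(k,\pi)$-clear} if no monomial occurring in $F$ has total degree exactly $k$ in the variables of its last colour. A substitution that respects the colours does not change the degree of a monomial in any colour, so it preserves this property.

\section{Odd Polynomials: A General Reduction and Results for Cubics}\label{sec-cubic}

The following lemma is the only link between polynomials and zero-sums that we need for general $d$. Its point is that the equations to be solved are diagonal.

\begin{Lemma}\label{lem-round}
Let $k\le d$ be odd, let $\pi$ be an order on $m$ colours, and let $n'$ be a multiple of $m$. Put $h=(n')^{d-1}$ and let $s\ge\D_{k,M}(G^h)$. Let $F$ be a $k$-reduced polynomial over $G$ of degree at most $d$ in $n's$ variables, with equally many of each colour. Then some block substitution of size $M$ respects the colours and turns $F$ into a $(k,\pi)$-clear polynomial in $n'$ variables, with equally many of each colour.
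\end{Lemma}

\begin{proof}
Split each colour class into $n'/m$ blocks of $s$ variables. List the blocks as $V_1,\ldots,V_{n'}$ so that their colours are nondecreasing with respect to $\pi$. We choose $v_1,v_2,\ldots$ in turn, with $v_j$ supported on $V_j$.

Suppose that $v_1,\ldots,v_{j-1}$ have been chosen. There are at most $h$ monomials $w$ in $y_1,\ldots,y_{j-1}$ of degree at most $d-k$, including $w=1$. The coefficient of $y_j^kw$ in $F(\sum y_lv_l)$ does not depend on the later vectors. It comes from monomials of $F$ that have degree exactly $k$ in the variables of $V_j$. In such a monomial some variable of $V_j$ has an odd exponent, and this exponent must be $k$ because $F$ is $k$-reduced. Hence the coefficient has the form
$$\sum_{a\in V_j}v_j(a)^kg_{a,w},$$
where the $g_{a,w}\in G$ are already determined. Regard the $s$ vectors $(g_{a,w})_w$ as a sequence in $G^h$. By the choice of $s$, some $v_j$ with $0<|v_j|\le M$ makes all these coefficients vanish.

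The new polynomial is $k$-reduced. Suppose that a monomial occurring in it has degree $k$ in its last colour. As before, this degree is carried by a single variable $y_j$. The other variables of the monomial have earlier colours, and hence smaller indices. So the monomial is of the form $y_j^kw$, a contradiction.
\end{proof}

For cubic polynomials, one order and its reverse are enough.

\begin{Theorem}\label{thm-cubic}
Let $\ell$, $m$ and $M$ be positive integers with $|G|<(M+1)^\ell$ and $m\ge\D_{3,M}(G)$. Then every odd polynomial over $G$ of degree at most $3$ in at least $\ell^4m^6$ variables has a zero $x$ with $0<|x|\le M^3$.
\end{Theorem}

\begin{proof}
Lemma \ref{lem-box} gives $\D_{1,M}(G^h)\le h\ell$ for all $h\ge1$. Let $\pi$ be the natural order on $[1,m]$. Apply Lemma \ref{lem-round} with $k=1$, $n'=m^2\ell$ and $s=\ell(n')^2$, noting that $n's=\ell^4m^6$. We obtain a $(1,\pi)$-clear polynomial with $m\ell$ variables of each colour.

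Next choose $v_m,v_{m-1},\ldots,v_1$ in this order, with $v_j$ supported on colour $j$. At stage $j$ we require the coefficients of $y_jy_l^2$ to vanish for all $l>j$. These are fewer than $m$ linear conditions on $m\ell$ unknowns, so there is a solution with $0<|v_j|\le M$.

The resulting polynomial is still $(1,\pi)$-clear. Thus it contains no monomial $y_j$, no product of three distinct variables, and no $y_l^2y_j$ with $l<j$. It therefore has the form $\sum_{j=1}^my_j^3g_j$, and it has a zero with $0<|y|\le M$. Undoing the two substitutions gives the required $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-poly} for $d=3$]
For (i), take $M=1$ and $\ell=m=\lfloor E\rfloor+1$, which is permitted by Lemma \ref{lem-box}. For (ii), take $M=\lfloor N^{1/3}\rfloor$. When $N$ is large we have $|G|\le M^{4E}$. So we may take $\ell=\lceil4E\rceil$ and, by Theorem \ref{thm-dav}, $m=O(E^2)$. Then $\ell^4m^6=O(E^{16})$.
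\end{proof}

\section{Odd Polynomials: Asymptotic Bounds}\label{sec-asymp}

In degree $5$ two orders no longer suffice, because the variable with odd exponent in $y_i^2y_jy_l^2$ may lie between the other two. We need a family of orders in which every variable of every monomial comes last at least once. We include the short proof that small families of this kind exist. In this section $d\ge3$ is odd, and $C_2,C_3,\ldots$ depend only on $d$.

\begin{Lemma}[Hajnal and Spencer \cite{Spencer}]\label{lem-orders}
For every $m\ge1$ there is a family of at most $C_2\log\log16m$ linear orders on $[1,m]$ with the following property. For any $j\in[1,m]$ and any set $J$ of at most $d-1$ other elements, some order in the family places $j$ after every element of $J$.
\end{Lemma}

\begin{proof}
Identify the elements with distinct binary strings of length $\ell=\lceil\log_22m\rceil$. Each $w\in\{0,1\}^\ell$ defines a lexicographic order: of two strings, the later is the one that agrees with $w$ in the first position where they differ. This order places $j$ after all of $J$ as soon as $w$ agrees with $j$ in at most $d-1$ specified positions.

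There are at most $(2\ell+1)^{d-1}$ ways to prescribe at most $d-1$ bits, and a random $w$ meets a given prescription with probability at least $2^{1-d}$. Hence some $t$ strings meet all the prescriptions whenever $(2\ell+1)^{d-1}\exp(-2^{1-d}t)<1$. This holds for some $t\ll_d\log\log16m$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-poly} and \ref{thm-ineq}]
Let $L\ge16$ and $M\ge1$ be integers. In Steps 1 and 2 we assume that
\begin{equation}\label{solver}
\D_{k,M}(G^h)\le(Lh)^2\quad\mbox{for all odd }k\le d\mbox{ and all }h\le h_0.
\end{equation}
Here $h_0$ is the largest value of $h$ for which Lemma \ref{lem-round} is used in Step 2. It depends only on $d$ and $L$.

\medskip
\textbf{Step 1:} For each $m\ge1$ there is an integer $\nu(m)\ge m$ with
$$\log(L\nu(m))\le(\log Lm)^{C_3}$$
and the following property. For odd $k\le d$, every $k$-reduced polynomial of degree at most $d$ in $\nu(m)$ variables can be turned into a $(k+2)$-reduced polynomial in $m$ variables by at most $C_2\log\log Lm$ block substitutions of size $M$.

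Let $\pi_1,\ldots,\pi_t$ be the orders given by Lemma \ref{lem-orders}, so that $t\le C_2\log\log Lm$. Define
$$n_t=m,\qquad n_{i-1}=n_i\cdot(Ln_i^{d-1})^2\quad(1\le i\le t),\qquad\nu(m)=n_0.$$
Then $Ln_{i-1}\le(Ln_i)^{2d+1}$, and so
$$\log(Ln_0)\le(2d+1)^t\log Lm\le(\log Lm)^{C_3}.$$

Divide the $n_0$ variables equally among $m$ colours. For $i=1,\ldots,t$, apply Lemma \ref{lem-round} with $\pi=\pi_i$ and $n'=n_i$; this is allowed by \eqref{solver}. By the remarks in Section \ref{sec-notation}, the final polynomial is $k$-reduced and is $(k,\pi_i)$-clear for every $i$. It has one variable $y_j$ of each colour $j$.

Consider a monomial of degree at most $d$ in which $y_j$ has exponent $k$. It involves at most $d-1$ other variables, so $j$ is its last colour for some $\pi_i$. Hence it does not occur, and the polynomial is $(k+2)$-reduced.

\medskip
\textbf{Step 2:} Put $\tau=\lceil C_5\log\log L\rceil$. Every odd polynomial of degree at most $d$ in at least $\exp((\log L)^{C_4})$ variables has a zero $x$ with $0<|x|\le M^\tau$.

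Put $m_{d+2}=1$, and $m_k=\nu(m_{k+2})$ for $k=d,d-2,\ldots,1$. Then $\log(Lm_1)\le(\log L)^{C_4}$ with $C_4=C_3^{(d+1)/2}$. Start with $m_1$ variables and apply Step 1 for $k=1,3,\ldots,d$. We arrive at an odd $(d+2)$-reduced polynomial in one variable, which must be zero. The number of substitutions used is at most
$$\frac{d+1}2\,C_2\log\log(Lm_1)\le C_5\log\log L$$
for a suitable $C_5$. Their composite has size $M^\tau$, which proves the claim.

\medskip
\textbf{Step 3:} Theorem \ref{thm-poly} holds.

For (i), take $M=1$ and $L=\lceil16E\rceil$. Lemma \ref{lem-box} gives $\D_{k,1}(G^h)\le Eh+1$, so \eqref{solver} holds.

For (ii), take $L=\lceil C_6E^2\rceil$ and $M=\lfloor N^{1/\tau}\rfloor$. For large $N$ we have $|G^h|\le M^{2\tau Eh}$. Only finitely many pairs $(k,h)$ appear in \eqref{solver}. So, once $N$ is large in terms of $d$ and $E$, Theorem \ref{thm-dav} gives
$$\D_{k,M}(G^h)\le C_7(\tau Eh)^2$$
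for all of them, where $C_7$ does not depend on $C_6$. If $C_6$ is large enough, then $C_7\tau^2\le L$ and $E^2\le L$, and \eqref{solver} follows.

In both cases Step 2 gives the required zero, and $(\log L)^{C_4}\le(\log3E)^C$ for a suitable $C=C(d)$. The case $d=1$ is contained in the case $d=3$.

\medskip
\textbf{Step 4:} Theorem \ref{thm-ineq} holds.

Put $E'=R(E+2d+3)$, so that $E'\ll_dRE$. Let $n$ be the number of variables required in Theorem \ref{thm-poly}(ii) for the parameter $E'$, using the bound from Section \ref{sec-cubic} when $d=3$. It suffices to show that $\Omega(d,R,E)\le n$.

Let $F_1,\ldots,F_R$ be real forms of odd degrees at most $d$ in $n$ variables. We may assume that $|F_j|=1$ for each $j$, and that $N>n^d$. Set
$$U=\lceil N^{E+d+1}\rceil,\qquad q=UN^{d+1}.$$
Let $\widetilde F_j$ be obtained from $UF_j$ by rounding each coefficient to a nearest integer. Each form has at most $n^d$ monomials, so for $|x|\le N$ we have
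\begin{equation}\label{rounding}
|\widetilde F_j(x)|<q\quad\mbox{and}\quad|UF_j(x)-\widetilde F_j(x)|\le N^{d+1}.
\end{equation}
Reduced modulo $q$, the system $(\widetilde F_1,\ldots,\widetilde F_R)$ is an odd polynomial of degree at most $d$ over $G=(\Z/q\Z)^R$, and $|G|\le N^{E'}$. For large $N$, Theorem \ref{thm-poly}(ii) gives $x\in\Z^n$ with $0<|x|\le N$ and $\widetilde F_j(x)\equiv0\pmod q$ for all $j$. By \eqref{rounding} we get $\widetilde F_j(x)=0$, and then
$$|F_j(x)|\le N^{d+1}/U\le N^{-E}\qquad(1\le j\le R).\qedhere$$
\end{proof}

\end{document}
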